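\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\uH}{\underline{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title[Finite generation of cohomology in the Verlinde category]
{Symmetric algebras in the Verlinde category, finite generation
of cohomology, and the Benson--Etingof conjecture}
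\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The cohomology ring of a finite group was shown to be finitely generated
around 1960 by Golod, Venkov and Evens (see \cite{Ev1}). Friedlander and
Suslin \cite{FS} extended this to finite group schemes in 1997, and
Drupieski \cite{Dr} to finite supergroup schemes in 2016. Etingof and
Ostrik conjectured that the same holds for every finite tensor category
\cite[Conjecture 2.18]{EO1}. In characteristic $p$, however, even the
symmetric case goes well beyond supergroups. For $p\ge 5$ the Verlinde
category $\Ver_p$ has no fiber functor to supervector spaces, and the
finite symmetric tensor categories with exact Frobenius functor are
precisely those which have a fiber functor to $\Ver_p$ \cite{EO2}.
To our knowledge, the conjecture has remained open for this class for
every $p\ge 5$.

Our main goal is to prove it for this class, in every characteristic.
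In other words, we show that every finite group scheme in $\Ver_p$ has
finitely generated cohomology. The proof uses the results of \cite{FS},
but not those of \cite{Dr}, so it also gives a new proof for supergroups.
Its core is the construction of universal cohomology classes for general
linear groups in $\Ver_p$. They have degree $(c+1)p^{r-1}$, where $L_c$
runs over the nontrivial simple objects of $\Ver_p$. For the odd line,
$c=p-1$, this is the degree $p^r$ found by Drupieski.

One step of the method has a parallel in the work of Etingof and Rains \cite{ER} on central
extensions of preprojective algebras, which builds on \cite{MOV}. There
an algebra is first computed among ordinary representations of quantum
$SL_2$, then replaced by a quotient made of tilting modules, and finally
sent to the fusion category, where it is a finite Frobenius algebra.
We apply a similar passage to symmetric algebras in characteristic $p$,
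and then to bounded complexes of tilting modules. The Frobenius twist of
an $SL_2$-module is sent in this way to a complex whose cohomology obeys
a parity rule. The rule forces all obstructions to the universal classes
to vanish.

The same computation applies to the higher Verlinde categories
$\Ver_{p^n}$. Benson and Etingof \cite{BE} proved that their cohomology
rings are finitely generated, and conjectured an explicit description of
these rings. As a second result, we prove this conjecture. We do not
treat group schemes in $\Ver_{p^n}$ for $n\ge 2$.

Several steps follow earlier work. The reduction of finite generation to
universal classes follows \cite{FS}. Drupieski and Kujawa \cite{DK}
evaluated Troesch's resolutions of Frobenius twists on superspaces, and
polynomial functors on general tensor categories were developed by
Coulembier \cite{Co2}. The almost exactness of the complex in Lemma
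\ref{vec} is due to Etingof \cite{Et}.

Section 2 collects what we need about the Verlinde category, group schemes
and polynomial functors. The finite generation theorem and the theorem on
universal classes are stated in Section 3. Section 4 studies symmetric
algebras and Frobenius twists in the Verlinde category, and Section 5
deduces the two theorems. Section 6 is devoted to the higher Verlinde
categories.

\section{Preliminaries}

\subsection{The Verlinde category}

We work over an algebraically closed field $k$ of characteristic $p$.
Since $\Ver_2$ is the category of vector spaces, which is covered by
\cite{FS}, we assume $p>2$ until Section 6.

Let $T(i)$ be the indecomposable tilting module over $SL_2$ with highest
weight $i$. For $1\le a\le p-1$ put $V_a=T(a-1)$; this is a simple module
of dimension $a$. The category $\mV=\Ver_p$ is the quotient of the category
of tilting modules by the morphisms which factor through sums of $T(i)$,
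$i\ge p-1$ (see \cite{Os}). It is a symmetric fusion category. We denote
the quotient functor by $\Phi$.

The simple objects of $\mV$ are $L_a=\Phi(V_a)$, and $L_1=\one$. The object
$\Pi=L_{p-1}$ is an odd line: $\Pi\otimes\Pi\cong\one$, with braiding $-1$.
We write $\Pi^j$ for its tensor powers. One has
$L_{p-a}\cong\Pi\otimes L_a$. The product $L_a\otimes L_b^*$ is multiplicity
free, and contains $\one$ exactly when $a=b$.

Let $2\le c\le p-1$ and $m=p-c$. Then for all $j$
\begin{equation}\label{sym}
S^jL_c\cong \Pi^j\otimes\Lambda^jL_m\cong\Pi^j\otimes\Phi(\Lambda^jV_m)
\end{equation}
(cf.\ \cite{EOV}). Indeed, for $j\le m+1\le p-1$ these objects are images
of symmetrizing or antisymmetrizing idempotents. They vanish for $j=m+1$,
and hence for all larger $j$. Thus the algebra $S(L_c)$ has finite length,
with top component $S^mL_c=\Pi^m$.

\subsection{Group schemes and their cohomology}

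An affine group scheme $G$ in $\mV$ is given by a commutative Hopf algebra
$\mO(G)$ in the ind-completion of $\mV$. It is finite if $\mO(G)$ has finite
length. A $G$-module is an $\mO(G)$-comodule in $\mV$, and these form a
tensor category $\Rep G$. Objects of $\mV$ are regarded as trivial
$G$-modules.

Let $\uH^*(G,M)$ be the cohomology of the cobar complex
$M\otimes\mO(G)^{\otimes *}$. It is a graded ind-object of $\mV$, and
$\Hom(N,\uH^j(G,M))=\Ext^j_G(N,M)$ for $N\in\mV$. We put
$H^j(G,M)=\Ext^j_G(\one,M)$, and omit $M$ when $M=\one$. The cup product
makes $\uH^*(G)$ a graded commutative algebra.

By a \emph{class of degree $j$} we mean a morphism $\Pi^j\to\uH^j(G)$.
Its square is an element of $H^{2j}(G)$. A module $B$ over $\uH^*(G)$ is
\emph{finite over} the classes $\zeta_1,\dots,\zeta_l$ if every
$\Hom(L_a,B)$ is finitely generated over $k[\zeta_1^2,\dots,\zeta_l^2]$.

For $N\in\mV$, let $U_N$ be the vector group with $\mO(U_N)=S(N)$, where $N$
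is primitive. Its cohomology has a second grading, by the degree in $N$,
which we call the weight.

\subsection{Strict polynomial functors}

Fix $r\ge1$ and put $q=p^r$. Let $\mP$ be the category of strict polynomial
functors of degree $q$ on vector spaces, and $I^{(r)}\in\mP$ the Frobenius
twist. If $\dim W\ge q$, then evaluation at $W$ identifies $\mP$ with the
category of polynomial $GL(W)$-modules of degree $q$ \cite{FS}. This category
has finite global dimension. We fix a bounded injective resolution $K$ of
$I^{(r)}$.

The injective objects of $\mP$ form a category $\mJ$. They are the summands
of sums of the functors $S^q(-\otimes W)$, or equivalently of products of
symmetric powers. One has
$$
\Hom(S^q(-\otimes W),S^q(-\otimes W'))
=\Hom_{\fS_q}(W^{\otimes q},W'^{\otimes q}).
$$
So $\mJ$ is equivalent to the category of Young modules, i.e.\ summands of
sums of the $\fS_q$-modules $W^{\otimes q}$. A Young module $P$ corresponds
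to the functor $J(Y)=Y^{\otimes q}\otimes_{\fS_q}P$.

This formula makes sense for $Y$ in any symmetric tensor category, so objects
and complexes of $\mJ$ can be evaluated on such $Y$. Maps built from
multiplication, comultiplication and permutation of factors come from maps of
Young modules which do not depend on $Y$. We also put
$$
(\Theta J)(Y)=Y^{\otimes q}\otimes_{\fS_q}(P\otimes\mathrm{sgn}).
$$
Thus $\Theta$ replaces symmetric powers by exterior powers.

We will use the following results.

(P1) (\cite[\S4]{FS}) $\Ext^j_\mP(I^{(r)},I^{(r)})=0$ for odd $j$.

(P2) (\cite[Theorems 1.2, 1.5]{FS}) There are elements
$\eta_i\in\Ext_\mP^{2p^{i-1}}(I^{(r)},I^{(r)})$, $1\le i\le r$, with the
following property. Let $H$ be a closed subgroup scheme of the $r$-th
Frobenius kernel of $GL(W)$. Then $W^{(r)}$ is a trivial $H$-module, so each
$\eta_i$ restricts to a matrix with entries in $H^*(H)$, and $H^*(H)$ is
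finite over these entries.

(P3) (Ringel duality, \cite{Do,Ch,To}) The functor $\Theta$ induces an
equivalence $K^b(\mJ)\to D^b(\mP)$, and $\Theta K\cong I^{(r)}[1-q]$.

Write $K(Y\oplus Y')=\bigoplus_{i=0}^q K^{\langle i\rangle}(Y,Y')$, where $i$
is the degree in $Y'$.

\begin{lemma}\label{add}
For $0<i<q$ the complex $K^{\langle i\rangle}$ is contractible, by a homotopy
consisting of maps of Young modules over $\fS_{q-i}\times\fS_i$. Hence
$$
H^*(K(Y\oplus Y'))=H^*(K(Y))\oplus H^*(K(Y'))
$$
for all $Y,Y'\in\mV$.
\end{lemma}

\begin{proof}
On vector spaces, $K^{\langle i\rangle}$ is a bounded complex of injective
bifunctors. It is acyclic, because $I^{(r)}$ is additive. So it is
contractible. As above, morphisms of injective bifunctors are maps of Young
modules, so the homotopy can be evaluated in $\mV$.
\end{proof}

\section{Cohomology of finite group schemes in the Verlinde category}

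\subsection{Finite generation}

Our main result is the following.

\begin{theorem}\label{main}
(i) Let $G$ be a finite group scheme in $\Ver_p$. Then $H^*(G)$ is a finitely
generated algebra, and $H^*(G,M)$ is a finitely generated module over it for
every $M\in\Rep G$.

(ii) Let $\mC$ be a finite symmetric tensor category which admits a symmetric
tensor functor to $\Ver_p$. Then $\Ext^*_\mC(\one,\one)$ is a finitely
generated algebra, and $\Ext^*_\mC(\one,M)$ is a finitely generated module
over it for every $M\in\mC$.
\end{theorem}

We give the proof in Subsection \ref{pfmain}.

\subsection{Universal classes}\label{univ}

Let $X=\bigoplus_a X_a\otimes L_a\in\mV$, where the $X_a$ are vector spaces.
Choosing bases, we write $X=\bigoplus_{s\in\Sigma}L_{a(s)}$. Put
$N_{st}=L_{a(t)}^*\otimes L_{a(s)}$. The algebra
$$
S(X^*\otimes X)=\bigotimes_{s,t}S(N_{st})
$$
is the bialgebra of functions on the monoid of endomorphisms of $X$. It coacts
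on $X$ by the coevaluation maps $L_{a(s)}\to L_{a(t)}\otimes N_{st}$. We give
$L_{a(s)}$ the weight $\ep_s\in\mathbb Z^\Sigma$, and $N_{st}$ the weight
$\ep_s-\ep_t$.

If $a(s)=a(t)$, let $x_{st}:\one\to N_{st}$ be the invariant which is sent to
$1$ by evaluation. These are the usual coordinates on $\prod_a GL(X_a)$. The
coproduct of $x_{st}$ is $\sum_v x_{vt}\otimes x_{sv}$, with $a(v)=a(s)$, plus
terms which factor through $L_c\otimes L_c^*$ with $c\ne1$. By \eqref{sym}, such
terms have zero $p$-th power. Hence
$$
\Delta(x_{st}^q)=\sum_v x_{vt}^q\otimes x_{sv}^q .
$$
So the vector space with basis $f_s$, $a(s)=a$, is a comodule under
$f_s\mapsto\sum_t f_t\otimes x_{st}^q$. We denote it by $F_a$.

The $r$-th Frobenius kernel $G_r(X)$ of $GL(X)$ is defined by
$$
\mO(G_r(X))=S(X^*\otimes X)/(x_{st}^q-\delta_{st}).
$$
It is a finite group scheme, and it acts trivially on each $F_a$. Its
cohomology is graded by weights.

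For $s\ne t$, let $U_{st}\subset G_r(X)$ be the root subgroup whose coordinates
are $N_{st}$. It is the product of the groups $U_{L_c}$, over the nontrivial
summands $L_c$ of $N_{st}$, and of one more factor if $a(s)=a(t)$. This factor
is the Frobenius kernel $\mathbb G_{a(r)}$ of the additive group.

\begin{theorem}\label{classes}
Assume that $\dim X_a\ge q$ for all $a$, and let $s\ne t$. Then $G_r(X)$ has
classes of weight $q(\ep_s-\ep_t)$ such that $\uH^*(U_{st})$ is finite over
their restrictions. One can take

(i) one class of degree $(c+1)p^{r-1}$ for each nontrivial summand $L_c$ of
$N_{st}$, and

(ii) if $a(s)=a(t)$, one class of each of the degrees $2,2p,\dots,2p^{r-1}$.
\end{theorem}

We give the proof in Subsection \ref{pfclasses}.

\section{Symmetric algebras and Frobenius twists in the Verlinde category}

\subsection{The symmetric algebra of a simple object}

\begin{lemma}\label{vec}
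Let $L=L_c$, where $2\le c\le p-1$. There is a class $u$ of $U_L$, of degree
$c+1$ and weight $p$, such that
$$
\uH^*(U_L)=\bigoplus_{n\ge0}\bigoplus_{j=0}^c\Lambda^jL\cdot u^n,
$$
where $\Lambda^jL$ has degree $j$ and weight $j$. In particular, $\uH^*(U_L)$ is
finite over $u$, and its part of weight $q$ is spanned by $u^{q/p}$.
\end{lemma}

\begin{proof}
Consider the de Rham complex with terms $S(L)\otimes\Lambda^jL$, $0\le j\le c$.
It is a complex of injective $U_L$-modules. If $c<p-1$ then $\Lambda^{c+1}L=0$.
So in weights $1,\dots,p-1$ no term has been omitted, and the complex is exact
in these weights by Euler's identity. By \eqref{sym}, its only term of weight
$\ge p$ is $S^{p-c}L\otimes\Lambda^cL=\Pi^{c+1}$. We get an exact sequence
$$
0\to\one\to S(L)\to S(L)\otimes L\to\dots\to S(L)\otimes\Lambda^cL
\to\Pi^{c+1}\to0 .
$$
Let $u$ be its class. Splicing copies of the sequence, we obtain an injective
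resolution of $\one$ on which $u$ acts by the shift. The invariants of its terms
are the objects $\Lambda^jL\cdot u^n$. Their weights $j+pn$ are distinct, so the
differential on invariants is zero.
\end{proof}

{\bf Remark.} The algebra $S(L_2)$ is the counterpart in characteristic $p$ of
the quantum symmetric algebra of \cite{MOV,ER}. Its images under tensor functors
to bimodules are preprojective algebras, and the sequence above is the source of
their periodicity.

\subsection{Complexes of tilting modules}\label{tilt}

Let $\mS$ be the stable category of finite dimensional graded modules over
$k[e]/(e^p)$, where $e$ has weight $2$. It is the quotient of the bounded derived
category by the perfect complexes \cite{Ri}. The raising operator defines a
triangulated functor $D^b(\Rep SL_2)\to\mS$. It kills the modules $T(i)$,
$i\ge p-1$, since they are free over $k[e]/(e^p)$.

For $1\le b\le p$ let $B(b,\gamma)$ be the Jordan block with weights
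$\gamma-b+1,\gamma-b+3,\dots,\gamma+b-1$. Thus $V_b=B(b,0)$. The injective hull
of $B(b,\gamma)$ is $B(p,\gamma+b-p)$, so
\begin{equation}\label{shift}
B(b,\gamma)[1]\cong B(p-b,\gamma-p)\qquad(b<p).
\end{equation}

\begin{lemma}\label{transport}
For a bounded complex $C$ of tilting modules there are isomorphisms
$$
\Hom_\mV(L_a,H^j(\Phi C))\cong\Hom_\mS(V_a,C[j]),
$$
natural in $C$.
\end{lemma}

\begin{proof}
Let $a,b<p$, and suppose that there is a nonzero map $B(a,0)\to B(b,\gamma)$. The
image of the generator has weight $1-a$ and is killed by $e^a$. This gives
$2-a-b\le\gamma\le-|a-b|$.

If $\gamma\le-p$, then $a+b\ge p+2$, and so $\gamma<a+b-2p$. In this case
$B(b,\gamma)$ contains the weight $a+1-2p$ of the generator of the injective hull
of $B(a,0)$, and the map factors through this hull. If $\gamma=0$, then $a=b$ and
the map is a scalar.

By \eqref{shift}, it follows that $\Hom_\mS(V_a,V_b[j])$ is $k$ if $a=b$ and $j=0$,
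and is zero otherwise. So for a tilting module $T$ we have $\Hom_\mS(V_a,T[j])=0$
for $j\ne0$. Moreover, $\Hom_\mS(V_a,T)$ and $\Hom_\mV(L_a,\Phi T)$ are the same
quotient of $\Hom_{SL_2}(V_a,T)$. The lemma follows by filtering $C$ by its terms.
\end{proof}

The right hand side depends only on the image of $C$ in $D^b(\Rep SL_2)$. So we
may compute with modules which are not tilting, and read off the answer in $\mV$.

\subsection{The Frobenius twist}

For any $L\in\mV$, let $Y_L=\one\oplus L\subset S(L)$. This is a $U_L$-module with
trivial submodule $\one$ and trivial quotient $L$. By Lemma \ref{add}, the maps
$$
K(\one)\to K(Y_L)\to K(L)
$$
form a distinguished triangle in the derived category of graded $U_L$-modules. Also
$K(\one)\cong\one$. The connecting morphism gives maps
$$
\partial_L:H^j(K(L))\to\uH^{j+1}(U_L),
$$
whose images have weight $q$.

\begin{proposition}\label{twist}
Let $L=L_c$, where $2\le c\le p-1$.

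(i) The object $H^j(K(L))$ is a multiple of $\Pi^{j+1}$, and it is zero for $j\le0$.

(ii) For $j=(c+1)p^{r-1}-1$ there is a morphism $\theta:\Pi^{j+1}\to H^j(K(L))$ such
that $\partial_L\theta=u^{q/p}$.
\end{proposition}

\begin{proof}
Put $m=p-c$. For $J\in\mJ$ the module $(\Theta J)(V_m)$ is tilting, since all exterior
powers of $V_m$ are tilting. Applying $\Phi$ to the projection
$V_m^{\otimes q}\otimes P\to(\Theta J)(V_m)$, we get a map
\begin{equation}\label{eval}
J(L)=\Pi\otimes(\Theta J)(L_m)\to\Pi\otimes\Phi((\Theta J)(V_m)),
\end{equation}
natural in $J$. It is an isomorphism for products of symmetric powers by \eqref{sym},
and hence for all $J$.

(i) By (P3), the complex $(\Theta K)(V_m)$ is isomorphic to $V_m^{(r)}[1-q]$ in the
derived category. The operator $e$ acts by zero on $V_m^{(r)}$. So this module is the
sum of the blocks $B(1,pn)$, where
$$
n=wq/p,\qquad w=1-m,\ 3-m,\ \dots,\ m-1.
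$$
By \eqref{shift}, $B(1,pn)$ is $V_1[-n]$ for even $n$ and $V_{p-1}[-n]$ for odd $n$. By
Lemma \ref{transport} and \eqref{eval}, this block contributes $\Pi^{n+1}$ to
$H^*(K(L))$ in degree $j=q-1+n$. We have $j\equiv n \pmod 2$, and the smallest value of
$j$ is $(c+1)p^{r-1}-1>0$.

(ii) We first show that $\partial_L$ comes from a morphism in $K^b(\mJ)$. For this, let
$L$ be arbitrary. Let $\Omega_i(L)$ be the part of weight $i$ of the reduced cobar complex
of $U_L$. Its terms are sums of products of symmetric powers, and $\Omega=\Omega_q$ is a
bounded complex in $\mJ$.

The part of weight $q$ of the reduced cobar complex with coefficients in $K(Y_L)$ is
$$
D(L)=\bigoplus_{i=0}^qK^{\langle i\rangle}(\one,L)\otimes\Omega_{q-i}(L).
$$
Its differential is built from that of $K$, and from multiplications, comultiplications
and permutations. So $D$ is also a bounded complex in $\mJ$.

The differential does not increase $i$. The subcomplex $i=0$ is homotopy equivalent to
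$\Omega$, and the quotient $i=q$ is $K$. The other subquotients are contractible by
Lemma \ref{add}. We thus obtain a distinguished triangle
$$
\Omega\to D\to K\xrightarrow{\ \partial\ }\Omega[1]
$$
in $K^b(\mJ)$, and $\partial_L$ is the map induced by $\partial(L)$ on cohomology. For
$L=\one$ the map $\partial_L$ is nonzero, because the Frobenius twist of the standard
two-dimensional representation of the additive group does not split. Hence
$\partial\ne0$.

The complex $\Theta\Omega$ is the part of weight $q$ of the cobar complex of the exterior
coalgebra. By Koszul duality, it is isomorphic to $S^q[-q]$. So by (P3),
$\Theta\partial$ is a shift of a nonzero morphism $I^{(r)}\to S^q$. Such a morphism is a
multiple of the $q$-th power map.

Now return to $L=L_c$. By \eqref{eval} and Lemma \ref{transport}, to prove that
$\partial_L\ne0$ it suffices to show that the composition
$$
B(1,q(1-m))\subset V_m^{(r)}\to S^qV_m
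$$
is nonzero in $\mS$. Its image is the lowest weight space of $S^qV_m$. The projection onto
this weight space commutes with $e$, so the composition is a split injection. Hence it is
nonzero in $\mS$. The claim now follows from (i) and the last statement of Lemma
\ref{vec}.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{classes}}

\subsection{Extensions between Frobenius twists}

We keep the notation of Subsection \ref{univ}, and assume that $\dim X_a\ge q$ for all
$a$. Let $\mR$ be the category of comodules in $\mV$ over the coalgebra
$S^q(X^*\otimes X)$. Its objects are graded by weights, and they restrict to graded
$G_r(X)$-modules.

\begin{lemma}\label{additive}
Suppose that all weights of $M\in\mR$ have the form $q\ep_s$. Let $M_s$ be the weight
spaces. Then $M\cong\bigoplus_aF_a\otimes M_{s_a}$, where $s_a$ is any index with
$a(s_a)=a$.
\end{lemma}

\begin{proof}
By weights, the coaction has components $\rho_{st}:M_s\to M_t\otimes S^qN_{st}$. Let
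$s\ne t$. The vector group $U_{N_{st}}$ acts trivially on $M_t$ and on
$(M_s\oplus M_t)/M_t$. So the coefficients of $\rho_{st}$ are primitive, that is, they lie
in $\uH^1(U_{N_{st}})$. By Lemma \ref{vec}, the groups $U_{L_c}$ with $c\ge2$ have no
primitives of weight $q$. Hence $\rho_{st}=0$ if $a(s)\ne a(t)$, and
$\rho_{st}=\phi_{st}\otimes x_{st}^q$ otherwise.

In the second case, the transposition of $s$ and $t$ in $GL(X_{a(s)})$ acts on $M_s$ by
$\phi_{st}$. So $\phi_{st}$ is an isomorphism. Translating $\rho_{st}$ by this
transposition, we find that $\rho_{ss}=\mathrm{id}\otimes x_{ss}^q$. Finally,
coassociativity gives $\phi_{tv}\phi_{st}=\phi_{sv}$.
\end{proof}

For $M\in\mR$, let $M_{[b]}$ be the sum of the weight spaces whose weights involve only
those $\ep_s$ with $a(s)=b$. The space $E_bM=\Hom_\mV(\one,M_{[b]})$ is a polynomial
$GL(X_b)$-module of degree $q$. This defines an exact functor $E_b:\mR\to\mP$. Note that
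$E_b(F_a\otimes L_c)$ is $I^{(r)}$ if $a=b$ and $c=1$, and is zero otherwise.

For $J\in\mJ$ consider $J(X\otimes L_b^*)\in\mR$, where the action on $L_b^*$ is trivial.
The evaluation $L_b\otimes L_b^*\to\one$ gives a map $E_bJ(X\otimes L_b^*)\to J$.

\begin{lemma}\label{adj}
The induced map
$\Hom_\mR(M,J(X\otimes L_b^*))\to\Hom_\mP(E_bM,J)$
is an isomorphism. In particular, $J(X\otimes L_b^*)$ is injective in $\mR$.
\end{lemma}

\begin{proof}
It is enough to treat the injective cogenerator $J=S^q(-\otimes X_b^*)$. Then
$J(X\otimes L_b^*)$ is the summand $S^q((X_b\otimes L_b)^*\otimes X)$ of the cofree
comodule $S^q(X^*\otimes X)$. Composition with the counit identifies both Hom spaces with
$\Hom_\mV(M_{[b]},\one)=(E_bM)^*$.
\end{proof}

Put $K_b=K(X\otimes L_b^*)$. By Lemma \ref{adj},
\begin{equation}\label{Kb}
\Hom_{D^b(\mR)}(M,K_b[j])=\Ext^j_\mP(E_bM,I^{(r)}).
\end{equation}
By Lemmas \ref{add} and \ref{additive},
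$$
H^j(K_b)=\bigoplus_aF_a\otimes H^j(K(L_a\otimes L_b^*)).
$$
So by Proposition \ref{twist}(i), $H^0(K_b)=F_b$, and for $j>0$ the object $H^j(K_b)$ is a
sum of objects $F_a\otimes\Pi^{j+1}$. Consider the truncation triangle
\begin{equation}\label{tri}
F_b\to K_b\to\tau_{>0}K_b\xrightarrow{\ \delta\ }F_b[1].
\end{equation}
Under \eqref{Kb}, composition with $F_b\to K_b$ is the map on Ext groups induced by $E_b$.

\begin{proposition}\label{pure}
(i) $\Ext^j_\mR(F_a\otimes L_c,F_b)=0$ unless $L_c\cong\Pi^j$.

(ii) The map $E_b:\Ext^j_\mR(F_b,F_b)\to\Ext^j_\mP(I^{(r)},I^{(r)})$ is surjective.

(iii) For each $j>0$ there is a morphism $\sigma:H^j(K_b)[-j]\to\tau_{>0}K_b$ in
$D^b(\mR)$ which induces the identity on $H^j$.
\end{proposition}

\begin{proof}
(i) We use induction on $j$, for all $a,b,c$ at once. Put $M=F_a\otimes L_c$, and assume
that $L_c\not\cong\Pi^j$. The triangle \eqref{tri} gives an exact sequence
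$$
\Hom(M,\tau_{>0}K_b[j-1])\to\Ext^j_\mR(M,F_b)\to\Ext^j_\mP(E_bM,I^{(r)}).
$$
The right term vanishes by (P1). The left term is filtered by subquotients of the groups
$\Ext^{j-1-i}_\mR(M,H^i(K_b))$, $i>0$. By induction, such a group can be nonzero only if
$L_c\otimes\Pi^{i+1}\cong\Pi^{j-1-i}$. This would mean that $L_c\cong\Pi^j$.

(ii) By (P1) we may assume that $j$ is even. The cokernel embeds into
$\Hom(F_b,\tau_{>0}K_b[j])$. This space is filtered by subquotients of the groups
$\Ext^{j-i}_\mR(F_b,H^i(K_b))$, $i>0$. They vanish by (i), because $j-i$ and $i+1$ have
different parity.

(iii) The obstruction lies in a space filtered by subquotients of the groups
$\Ext_\mR^{j-i+1}(H^j(K_b),H^i(K_b))$, $0<i<j$. They vanish by (i), because $j-i+1$ and
$(j+1)-(i+1)$ have different parity.
\end{proof}

\subsection{Proof of Theorem \ref{classes}}\label{pfclasses}

Put $a=a(s)$, $b=a(t)$, $N=N_{st}\cong L_a\otimes L_b^*$ and $U=U_{st}$.

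Let $L=L_c$ be a nontrivial summand of $N$, and take $j$ and $\theta$ from Proposition
\ref{twist}(ii). The weight space $q\ep_s$ of $H^j(K_b)$ is $H^j(K(N))$, which contains
$H^j(K(L))$. So we may regard $\theta$ as a morphism to this weight space. Consider
$$
\delta\sigma:H^j(K_b)\to F_b[j+1].
$$
The group $G_r(X)$ acts trivially on the source and on the target. After restricting to
it, we may therefore compose with $\theta$ and with the projection of $F_b$ to its weight
space $q\ep_t$. The result is a class $\zeta_c$ of $G_r(X)$, of degree
$j+1=(c+1)p^{r-1}$ and weight $q(\ep_s-\ep_t)$.

We claim that, up to a nonzero scalar, $\zeta_c$ restricts on $U$ to the class $u^{q/p}$ of
the factor $U_L$. We work in the derived category of graded $U$-modules. There are maps of
such modules
$$
X\otimes L_b^*\to Y_N\leftarrow Y_L ,
$$
where $\one\subset Y_N$ has weight $\ep_t$ and $N$ has weight $\ep_s$. The first map
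projects $X$ to the summands $s$ and $t$, and then applies the evaluation
$L_b\otimes L_b^*\to\one$. The second is the inclusion.

Apply $K$ to these maps. By Lemma \ref{add}, the map $K_b\to K(Y_N)$ is surjective on
cohomology. Hence $U$ acts trivially on $H^0(K(Y_N))$, and we have a projection of this
module to its weight space $q\ep_t$, which is $\one$. The higher cohomology of $K(Y_N)$ is
that of $K(N)$. It is a trivial $U$-module of weight $q\ep_s$.

We now have two morphisms $\Pi^{j+1}[-j]\to\tau_{>0}K(Y_N)$. One comes from
$\sigma\theta$, and the other from $\theta$ and the isomorphism
$K(L)\cong\tau_{>0}K(Y_L)$. They induce the same map on cohomology. Since $\uH^{>0}(U)$ has
no part of weight zero, there are no higher graded extensions between trivial modules of
the same weight. So the two morphisms are equal. Compose them with
$$
\tau_{>0}K(Y_N)\to H^0(K(Y_N))[1]\to\one[1].
$$
By naturality of truncation triangles, the first gives $\zeta_c|_U$, and the second gives
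$\partial_L\theta=u^{q/p}$, up to nonzero scalars. This proves the claim.

Next suppose that $a=b$. By Proposition \ref{pure}(ii), the elements $\eta_i$ of (P2) lift
to $\Ext^*_\mR(F_b,F_b)$. Let $\zeta_i'$ be the $(s,t)$ entry of the restriction of such a
lift to $G_r(X)$. This class has degree $2p^{i-1}$ and weight $q(\ep_s-\ep_t)$.

The functor $E_b$ is a direct summand of the restriction to $GL(X_b)$. So on the subgroup
$\mathbb G_{a(r)}=U\cap GL(X_b)$, the class $\zeta_i'$ becomes the $(s,t)$ entry of $\eta_i$.
All other entries of $\eta_i$ vanish on this subgroup, because the weights of
$H^{>0}(\mathbb G_{a(r)})$ are positive multiples of $\ep_s-\ep_t$. Thus by (P2),
$H^*(\mathbb G_{a(r)})$ is finite over the restrictions of the $\zeta_i'$.

By Lemma \ref{vec} and the K\"unneth formula, the quotient of $\uH^*(U)$ by the elements
$\zeta_c^2$ is a graded algebra $B$ of finite length if $a\ne b$. If $a=b$, it is
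$H^*(\mathbb G_{a(r)})\otimes B$ for such an algebra $B$. In the latter case, filter it by
the degree in $B$. On the successive quotients, the classes $\zeta_i'$ act through their
restrictions to $\mathbb G_{a(r)}$, so the whole quotient is finite over them. The graded
Nakayama lemma now shows that $\uH^*(U)$ is finite over the $\zeta_c$ and the $\zeta_i'$.
This completes the proof of Theorem \ref{classes}.

\subsection{Proof of Theorem \ref{main}}\label{pfmain}

Call a finite group scheme $G$ \emph{good} if $H^*(G)$ has finitely many homogeneous
elements of even degree which generate a subalgebra over which every $H^*(G,M)$ is finitely
generated. For (i) it suffices to show that every $G$ is good.

\begin{lemma}\label{kernel}
If $\dim X_a\ge q$ for all $a$, then $G=G_r(X)$ is good.
\end{lemma}

\begin{proof}
Use the entries of $g-1$, $g\in G$, as coordinates. The degree in these coordinates defines
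a decreasing filtration of the cobar complex $M\otimes\mO(G)^{\otimes *}$, which is finite
in each cohomological degree. The associated graded Hopf algebra of $\mO(G)$ has the same
generators and relations, and the generators are primitive. So it corresponds to a product
$\prod_{s,t\in\Sigma}\bar U_{st}$ of Frobenius kernels of vector groups. We obtain the May
spectral sequence
$$
E_1=\Hom\Bigl(\one,\ M\otimes\bigotimes_{s,t}\uH^*(\bar U_{st})\Bigr)\Longrightarrow H^*(G,M),
$$
which is a module over the spectral sequence for $M=\one$.

Consider the homomorphism
$$
\iota:G\to G_r(X\oplus X),\qquad g\mapsto\begin{pmatrix}g&g-1\\0&1\end{pmatrix}.
$$
Each pair $(s,t)$, including those with $s=t$, determines an entry $(s',t')$ of the upper
right block, and $s'\ne t'$. The pullback $\iota^*$ preserves the degree in the
coordinates, and identifies the coordinates of $U_{s't'}$ with those of $\bar U_{st}$.

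Let $\zeta$ be a cocycle of weight $q(\ep_{s'}-\ep_{t'})$ representing one of the classes of
Theorem \ref{classes} for $X\oplus X$. A product of coordinates of this weight has at least
$q$ factors. If it has exactly $q$, then all of them belong to $N_{s't'}$. So $\zeta$ is the
sum of $\zeta|_{U_{s't'}}$ and terms of degree $>q$. Hence the cocycle $\iota^*\zeta$ has
leading term $\zeta|_{U_{s't'}}$, regarded as a cocycle of $\bar U_{st}$.

The squares of these leading terms are therefore permanent cycles. By Theorem \ref{classes},
$E_1$ is a finitely generated module over the polynomial algebra on them. Then so is its
subquotient $E_\infty$. It follows that $H^*(G,M)$ is finitely generated over the squares of
the classes $\iota^*\zeta$.
\end{proof}

Now let $G$ be connected, so that the augmentation ideal of $\mO(G)$ is nilpotent. Take for
$X$ the regular representation. The matrix coefficients define a surjection of bialgebras
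$S(X^*\otimes X)\to\mO(G)$. For large $r$ it kills the elements $(x_{st}-\delta_{st})^q$, so
$G$ is a closed subgroup of $G_r(X)$. Adding a trivial module to $X$, we may assume that
$\dim X_a\ge q$ for all $a$.

The restriction $\Rep G_r(X)\to\Rep G$ is a surjective tensor functor between finite tensor
categories. So it preserves projective objects \cite[Theorem 2.5]{EO1}, and its right adjoint
$\mathrm{Ind}$ is exact. Hence $H^*(G,M)=H^*(G_r(X),\mathrm{Ind}\,M)$ as a module over
$H^*(G_r(X))$ (cf.\ \cite{NP}). By Lemma \ref{kernel}, $G$ is good.

Let $G$ be arbitrary. By \eqref{sym}, the nilradical of $\mO(G)$ contains all nontrivial
simple subobjects. So the quotient by it is the algebra of functions on a finite group
$\Gamma$. Idempotents lift uniquely, and this gives $G=G^0\rtimes\Gamma$ with $G^0$ connected.

The algebra $H^{\mathrm{even}}(G^0)$ is finitely generated. So it is finite over a subalgebra
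generated by homogeneous $\Gamma$-invariant elements $\zeta_1,\dots,\zeta_l$. We now use the
norm of Evens \cite{Ev2}. Represent $\zeta_i$ by a chain map $P\to\one[2j]$, where $P$ is a
resolution of $\one$ in $\Rep G^0$. The complex $\bigotimes_{\gamma\in\Gamma}\gamma P$, on which
$\Gamma$ permutes the factors, is a resolution of $\one$ in $\Rep G$. The product of the maps
$\gamma\zeta_i$ then defines an element of $H^*(G)$ which restricts to $\zeta_i^{|\Gamma|}$.

Let $B$ be the polynomial algebra on these $l$ elements. Then $H^*(G^0,M)$ is a finitely
generated $B$-module, with a $B$-linear action of $\Gamma$. By Evens' theorem \cite{Ev1},
$H^*(\Gamma,H^*(G^0,M))$ is finitely generated over $H^{\mathrm{even}}(\Gamma,k)\otimes B$. This is
the second page of the Hochschild--Serre spectral sequence for $H^*(G,M)$, and both tensor
factors act through permanent cycles. So $G$ is good, which proves (i).

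For (ii), extend the fiber functor to a $\mV$-linear symmetric tensor functor
$\mC\boxtimes\mV\to\mV$. Tannakian reconstruction \cite[\S8]{De} identifies $\mC\boxtimes\mV$ with
$\Rep G$, where $G$ is the finite group scheme of tensor automorphisms of the fiber functor.
Since $\mV$ is semisimple, $\mC$ is a direct summand of $\mC\boxtimes\mV$ as an abelian category.
So $\Ext^*_\mC(\one,M)=H^*(G,M)$ for $M\in\mC$, and (ii) follows from (i). This completes the proof
of Theorem \ref{main}.

\section{Relation to the higher Verlinde categories}

In this section $p$ is any prime. The computations with Jordan blocks in Subsection \ref{tilt}
remain valid for $p=2$.

\subsection{The conjecture of Benson and Etingof}

Let $n\ge1$. We recall the following from \cite{BEO,Co1}. The category $\Ver_{p^n}$ is a finite
symmetric tensor category, and it receives a full symmetric monoidal functor $\Phi_n$ from the
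tilting modules. This functor kills exactly the morphisms which factor through sums of $T(i)$,
$i\ge p^n-1$. The objects $\Phi_nT(i)$, $p^{n-1}-1\le i\le p^n-2$, are the indecomposable
projective objects, and they are also injective. The injective hull of $\one$ is
$\Phi_nT(2p^{n-1}-2)$, and $T(2p^{n-1}-2)$ has a one-dimensional space of $SL_2$-invariants.

For odd $p$ consider the algebra
$$
k[z_1,\dots,z_{n-1}]\otimes\Lambda(y_1,\dots,y_{n-1}),\qquad
\deg z_i=2-2p^{-i},\quad\deg y_i=1-2p^{-i}.
$$
For $p=2$ consider instead $k[y_1,\dots,y_{n-1}]$, with $\deg y_i=1-2^{-i}$. In both cases let
$\mathcal E_{n-1}(p)$ be the span of the monomials of integer degree. The following statement was
conjectured in \cite{BE}.

\begin{theorem}\label{BEthm}
The graded algebra $\Ext^*_{\Ver_{p^n}}(\one,\one)$ is isomorphic to $\mathcal E_{n-1}(p)$.
\end{theorem}

The proof rests on a version of Lemma \ref{transport} for $\Ver_{p^n}$.

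\subsection{Localized cohomology of a Frobenius kernel}

Let $\UU_n$ be the $n$-th Frobenius kernel of the upper unipotent subgroup of $SL_2$. Its group
algebra is $k[e_0,\dots,e_{n-1}]/(e_0^p,\dots,e_{n-1}^p)$, where $e_j$ has weight $2p^j$. For odd
$p$ one has
$$
H^*(\UU_n)=\Lambda(\lambda_0,\dots,\lambda_{n-1})\otimes k[\xi_1,\dots,\xi_n].
$$
Here $\lambda_j\in H^1$ and $\xi_j\in H^2$ both have weight $-2p^j$. For $p=2$ the ring is
$k[\lambda_0,\dots,\lambda_{n-1}]$, and we put $\xi_j=\lambda_{j-1}^2$.

For a bounded below complex $M$ of graded $\UU_n$-modules, put
$$
\HH(M)=H^*(\UU_n,M)[\xi_n^{-1}].
$$
Let $h^i(M)$ be its part of cohomological degree $i$ and weight zero. To an element of
cohomological degree $i$ and weight $w$ we assign the \emph{rational degree} $i+w/p^n$. Then
$\xi_n$ has rational degree $0$, and the other generators have nonnegative rational degree.

We have
\begin{equation}\label{hk}
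h^*(k)\cong\mathcal E_{n-1}(p).
\end{equation}
Indeed, for odd $p$ set $\xi_n=1$, $z_i=\xi_{n-i}$ and $y_i=\lambda_{n-i}$. The generator
$\lambda_0$ cannot occur in a monomial of weight zero, since all other generators have weight
divisible by $p$. For $p=2$ set $\lambda_{n-1}=1$ and $y_i=\lambda_{n-1-i}$.

\begin{lemma}\label{proj}
Let $P$ be a sum of modules $T(i)$, $i\ge p^{n-1}-1$. Then $h^j(P)=0$ for $j\ne0$. The spaces
$h^0(P)$ and $\Hom(\one,\Phi_nP)$ are the same quotient of $P^{SL_2}$.
\end{lemma}

\begin{proof}
We may take $P=T(i)$. If $i\ge p^n-1$, then $P$ is free over $\UU_n$ and all the spaces vanish.
Otherwise put $d=p^{n-1}$, and write $i=d-1+i_0+di_1$ with $0\le i_0<d$ and $0\le i_1\le p-2$. By
Donkin's formula \cite[II.E]{Ja},
$$
P=Q\otimes T(i_1)^{(n-1)},\qquad Q=T(d-1+i_0),
$$
and $Q$ is free over $\UU_{n-1}$. Hence
$H^*(\UU_n,P)=H^*(\UU_n/\UU_{n-1},P^{\UU_{n-1}})$.

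The highest and lowest weights of a graded free $\UU_{n-1}$-module of rank one differ by $2d-2$.
So the weights of $Q^{\UU_{n-1}}$ lie in $[d-1-i_0,\,d-1+i_0]\subset[0,2d-2]$. In particular,
$e_{n-1}$ acts on this space by zero. The weight $0$ occurs only for $i_0=d-1$, and then its
weight space is spanned by the $SL_2$-invariant vector.

Only the weights divisible by $d$, that is $0$ and $d$, contribute to $h^*(P)$. Divide the weights
by $d$, and recall that inverting the periodicity class of $k[e]/(e^p)$ gives Tate cohomology. We
find that the contributions to $h^j(P)$ are
$$
\Hom_\mS(k,B(i_1+1,0)[j])\quad\text{and}\quad\Hom_\mS(k,B(i_1+1,1)[j]),
$$
respectively. A nonzero map $k\to B(b,\gamma)$ exists only if $\gamma=1-b$. So by \eqref{shift}, the
second space always vanishes, and the first is nonzero only for $i_1=j=0$.

Thus $h^*(P)=0$ unless $i=2d-2$. In that case $h^*(P)=h^0(P)$ is spanned by the image of the
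invariant vector. The same holds for $\Hom(\one,\Phi_nP)$.
\end{proof}

Let $\St=T(p^{n-1}-1)$ be the Steinberg module.

\begin{lemma}\label{bound}
There is a constant $\kappa$ with the following property. If $M$ is a finite dimensional
$SL_2$-module and $M\otimes\St$ is tilting, then $h^j(M)=0$ for $j<-\kappa$.
\end{lemma}

\begin{proof}
For a finite dimensional graded $\UU_n$-module $N$, the module $\HH(N)$ is finitely generated over
$\HH(k)$. So it has a smallest rational degree $\mu(N)$, which we set to $+\infty$ if $\HH(N)=0$.
Only finitely many indecomposable tilting modules have $\HH\ne0$. Hence $\mu$ is bounded below on
tilting modules.

Let $M_j$ be the quotient of the group algebra of $\UU_n$ by $e_j,\dots,e_{n-1}$. Then $M_0=k$, and
$M_{n-1}$ is $\St$ up to a shift of weights. For $1\le j\le n-1$ there is an exact sequence
$$
0\to M_{j-1}\langle2p^j\rangle\to M_j\langle2p^{j-1}\rangle\xrightarrow{\,e_{j-1}\,}M_j\to M_{j-1}\to0,
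$$
where $\langle w\rangle$ raises the weights by $w$.

Tensor this sequence with $M$. It gives an operator on $\HH(M\otimes M_{j-1})$ of rational degree
$2-2p^{j-n}>0$. The cone of the underlying morphism is an extension of two fixed shifts of
$M\otimes M_j$. A nonzero element of smallest rational degree is not in the image of the operator,
so it survives in the cone. Therefore $\mu(M\otimes M_{j-1})\ge\mu(M\otimes M_j)-\kappa_j$, where
$\kappa_j$ does not depend on $M$. It follows that $\mu(M)-\mu(M\otimes\St)$ is bounded below
independently of $M$, in the sense that $\mu(M)\ge\mu(M\otimes\St)-\mathrm{const}$. This gives the
lemma.
\end{proof}

\subsection{Proof of Theorem \ref{BEthm}}

Let $A=\St\otimes\St^*$ be the endomorphism algebra of $\St$. Let $C$ be its Amitsur complex, with
terms $C^s=A^{\otimes(s+1)}$, $s\ge0$. This is a differential graded algebra in the category of
tilting modules, and its terms satisfy the hypothesis of Lemma \ref{proj}.

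Since $\St$ is an $A$-module, the augmented complex $k\to C$ becomes contractible after tensoring
with $\St$. Hence $C$ is a resolution of $k$ in $\Rep SL_2$, and $\Phi_nC$ is an injective
resolution of $\one$ in $\Ver_{p^n}$. By Lemma \ref{proj}, there is an isomorphism of algebras
$$
\Ext^*_{\Ver_{p^n}}(\one,\one)=H^*(\Hom(\one,\Phi_nC))\cong H^*(h^0(C^\bullet)).
$$

Let $C^{\ge s}$ be the subcomplex of terms of degree $\ge s$. It is quasi-isomorphic to $Z^s[-s]$,
where $Z^s\subset C^s$ is the module of cocycles. By the contractibility just noted,
$Z^s\otimes\St$ is a summand of $C^s\otimes\St$, and so is tilting. Thus by Lemma \ref{bound},
$h^i(C^{\ge s})=0$ for $i<s-\kappa$.

By Lemma \ref{proj}, the map $h^i(C^{\ge s+1})\to h^i(C^{\ge s})$ is an isomorphism for
$i\ne s,s+1$. Letting $s$ grow, we conclude that $h^i(C^{\ge s})=0$ for all $i<s$. The long exact
sequences for $C^{\ge s+1}\subset C^{\ge s}$ now show that
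$$
h^s(C^{\ge s})=\ker\bigl(h^0(C^s)\to h^0(C^{s+1})\bigr).
$$
They also show that this space maps onto $h^s(C)=h^s(k)$, and that the kernel is the image of
$h^0(C^{s-1})$. Hence $h^s(k)\cong H^s(h^0(C^\bullet))$.

These isomorphisms respect products, since the multiplication of $C$ maps
$C^{\ge s}\otimes C^{\ge t}$ to $C^{\ge s+t}$. Together with \eqref{hk}, this proves Theorem
\ref{BEthm}.

\end{document}
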